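\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\mc}{\mathcal}
\newcommand{\pd}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ld}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title[Nonuniqueness in Calder\'on's problem]{Nonuniqueness in Calder\'on's problem for continuous conductivities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
In every dimension $n\geq 3$ we construct two distinct continuous, positive, scalar conductivities with the same Dirichlet-to-Neumann map on the full boundary. They can be taken uniformly close to any given continuous conductivity, in particular to a constant, and equal to it outside a small ball. Earlier counterexamples gave neither continuity nor small contrast.
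\end{abstract}
\maketitle

\section{Introduction}
Fix a bounded Lipschitz domain $\Omega\subset\R^n$ and a scalar conductivity $\gamma$ on $\Omega$, bounded above and below by positive constants. A boundary voltage $f\in H^{1/2}(\pd\Omega)$ produces a potential $u_f\in H^1(\Omega)$ satisfying
\[\Div(\gamma\na u_f)=0\quad\text{in }\Omega,\qquad u_f|_{\pd\Omega}=f.\]
The resulting boundary current is recorded by the Dirichlet-to-Neumann map
\[\langle\Lambda_\gamma f,v|_{\pd\Omega}\rangle=\int_\Omega\gamma\na u_f\cdot\na v,\qquad v\in H^1(\Omega).\]
We show that in dimensions three and higher, $\gamma\mapsto\Lambda_\gamma$ fails to be injective on every nonempty open set of continuous conductivities.

\begin{theorem}\label{main}
Let $n\geq3$. Let $\gamma_0\in C(\overline\Omega)$ be positive, let $B\subset\Omega$ be an open ball, and let $\epsilon>0$. There are positive scalar functions $\gamma_1,\gamma_2\in C(\overline\Omega)$, equal to $\gamma_0$ outside a compact subset of $B$, such that
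\[\|\gamma_i-\gamma_0\|_\infty<\epsilon,\qquad \gamma_1\neq\gamma_2,\qquad \Lambda_{\gamma_1}=\Lambda_{\gamma_2}.\]
\end{theorem}

Calder\'on~\cite{Cal} asked whether $\Lambda_\gamma$ determines $\gamma$, and showed that the derivative of $\gamma\mapsto\Lambda_\gamma$ at a constant is injective on $L^\infty$. Taking $\gamma_0=1$ in Theorem~\ref{main}, we see that the map itself is not injective on any uniform neighborhood of a constant. In the plane the situation is different: there Astala and P\"aiv\"arinta~\cite{AP} proved uniqueness for all bounded measurable conductivities.

For $n\geq 3$, uniqueness was first obtained for smooth conductivities by Sylvester and Uhlmann~\cite{SU}. A long series of papers, including~\cite{Br,BT}, lowered the number of derivatives. Haberman and Tataru~\cite{HT} reached $C^1$, Caro and Rogers~\cite{CR} reached Lipschitz conductivities, and Haberman~\cite{Hab} reached $W^{1,n}$ for $n=3,4$. Chen, Jiang, Liu and Tao treated $W^{1,n}$ in the remaining dimensions~\cite{CJLT1}. They then proved uniqueness in $W^{1,2}$, and in $C^\alpha$ for $\alpha>\sqrt3-1$~\cite{CJLT2}; see also~\cite{Liu} for H\"older conductivities in three dimensions.

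Haberman~\cite{Hab} suggested that uniqueness might break down below one derivative, in view of the counterexamples to unique continuation in~\cite{Pl,Mi,Ma}. Such examples were used in~\cite{DKN} to disprove uniqueness for anisotropic conductivities with partial data. For the scalar problem with full data, a counterexample in three dimensions appeared recently in~\cite{OAI}. It was extended in~\cite{CJLT2} to all $n\geq3$ and to $W^{s,p}$ with $sp<1/2$. Both constructions are based on repeating a fixed block at smaller and smaller scales, and they give neither continuity nor small contrast. Thus it remained possible that continuity, or smallness in $L^\infty$, is enough for uniqueness.

The last step of our proof uses an idea from~\cite{OAI}. Suppose that $w$ is small and compactly supported, and that $\Div(\gamma\na w)$ is a measure on a set $\mc C$. If a solution $u$ vanishes on $\mc C$, then $u/(1+w)$ is a solution for the conductivity $(1+w)^2\gamma$, with the same Cauchy data. In~\cite{OAI} all solutions are constant on $\mc C$. This cannot be expected when $\gamma$ is close to one, but less is needed. By the Borsuk--Ulam theorem, it is enough that the restrictions of solutions to $\mc C$ form a finite-dimensional space. We will arrange this by making the potentials of all but finitely many Fourier modes on $\mc C$ compactly supported.

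The difficulty is the number of modes. The set $\mc C$ must have positive capacity, and hence dimension at least $n-2$, so it carries about $N^{n-2}$ modes of frequency $N$. A construction like that of~\cite{Pl} can extinguish one such mode, but when the contrast is small it requires a layer of thickness much larger than $1/N$. Even for $n=3$ there is no room to treat the modes one at a time.

We treat them simultaneously, using two observations. The first is that near a set of codimension two, the potentials in question do not depend on the angle $y$ around the set. They are therefore unaffected by any change in the $yy$ entry of a matrix conductivity. By changing only this entry, and only slightly, we can build a \emph{wire}: a solution supported in a prescribed thin tree, with a point source at the root. The second observation is that $N^{n-2}$ wires can pass through an $(n-1)$-dimensional cross-section if their radius is roughly $N^{-(n-2)/(n-1)}$. Over a unit distance such a wire loses a factor of roughly $\exp(-N^{(n-2)/(n-1)})$, whereas the modes lose $\exp(-N)$. So we may sample the modes very weakly at the bottom of a layer, carry the samples along wires, and arrive at the top with more than enough amplitude to cancel the modes.

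One layer cancels the field only up to a finite frequency. We let it emit a weak copy of each mode at a higher frequency, which drives the next layer. After infinitely many layers, of finite total thickness, nothing is left. The cancellations amount to countably many equations, which we solve by a fixed point theorem. These equations are stable under $H$-convergence, so we can first replace the matrix conductivity by a scalar microstructure.

A smooth set of codimension two has capacity zero, but only by a logarithm. We gain this logarithm by taking $\mc C$ to be a snowflake whose angles tend to zero. The angles cannot be square summable, and for this reason the method does not produce H\"older continuous conductivities. Nor do we estimate the modulus of continuity. Whether uniqueness holds in $C^\alpha$ for small $\alpha>0$ is not decided here.

\section{Notation}
Throughout, $n\geq3$. The constants $C,c$ and those implicit in $\lesssim$, $\sim$ and $O(\cdot)$ depend only on $n$, unless a subscript says otherwise. We write $B_r$ for the ball of radius $r$ about the origin, $\Gamma$ for the fundamental solution with $-\Delta\Gamma=\delta$, and $\kappa_\eta$ for a radial mollifier supported in $B_\eta$. We fix a smooth cutoff $\chi$, equal to one on $B_{1/4}$ and supported in $B_{1/3}$.

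Points are written $z=(x,y,t)$, where $x$ has $n-2$ components, and $e_y,e_t$ are the last two coordinate vectors. Set
\[\theta=\frac1{100n}.\]
A \emph{layer of order $N$} is a flat slab $\Sigma\times(0,T)$. Here $N^{-\theta}\leq T\leq1$, and $\Sigma$ is a rectangular torus in the variables $(x,y)$ whose periods lie in $[N^{-\theta},N^\theta]$. To such a layer we attach the numbers
\[\tau=N^{-20\theta},\qquad K=N^{3/\theta},\qquad E=\exp(-N^{1-4\theta}).\]
The region $t<\tau/2$ is called the \emph{gap}. We let $X$ be the space of real trigonometric polynomials on $\Sigma$ whose frequencies have length in $(0,K]$, with the $L^2$ norm.

A \emph{mode} is a function $\vp=\cos(k\cdot x)$ or $\vp=\sin(k\cdot x)$. In this formula each component of $x$ is rescaled to have period $2\pi$, and we use one representative of each pair $\pm k\in\Z^{n-2}\setminus\{0\}$. The \emph{degree} of $\vp$ is $|k|_\infty$. Its \emph{frequency} $\hat k>0$ is defined by $-\Delta\vp=\hat k^2\vp$, and depends on the periods.

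\section{Wires}
A \emph{tree of balls} is a finite family $B_\alpha=B(z_\alpha,r_\alpha)$, indexed by the vertices of a rooted tree, with the following properties. Each vertex $\alpha'$ has at most two children, and each child $\alpha$ satisfies
\[|z_\alpha-z_{\alpha'}|\leq r_{\alpha'}/4,\qquad r_{\alpha'}/2\leq r_\alpha\leq r_{\alpha'}.\]
Moreover, if the doubles of two balls meet, then their vertices are at most $C_0=1000n$ edges apart. We write $|\alpha|$ for the number of edges between $\alpha$ and the root. The balls may lie in $\R^n$, or in a layer whose periods are much larger than the radii.

We will construct a solution supported in $D=\bigcup B_\alpha$, for a coefficient that is close to the identity uniformly in the tree. Compactly supported solutions of a different kind were constructed by Filonov~\cite{Fi}.

Assume for now that the root is $B_1$, and let $\ld$ be a large integer. On $D'=D\setminus\{0\}$ define
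\begin{gather*}
\omega_\alpha=10^{-|\alpha|}\big(1-|z-z_\alpha|^2/r_\alpha^2\big),\qquad \omega=\max_\alpha\omega_\alpha,\\
d(z)=\min\big\{|z|,\ \max_\alpha(r_\alpha-|z-z_\alpha|)\big\},\qquad \ell=d/\ld.
\end{gather*}
Away from the origin the solution will have size $\omega^\ld$ and wavelength $\ell$.

Call $\alpha$ \emph{active} at $z$ if $\omega_\alpha(z)\geq\omega(z)/2$. The balls containing $z$ are bounded in number, and their radii and weights $10^{-|\alpha|}$ are comparable. Hence, if $\alpha$ is active at $z$ and $|z|\geq1/20$, then $r_\alpha-|z-z_\alpha|\sim d(z)$. We also have $|z-z_\alpha|\geq r_\alpha/20$, because on $B(z_\alpha,r_\alpha/4)$ the parent $\alpha'$, if there is one, satisfies $\omega_{\alpha'}\geq7\omega_\alpha$. Therefore
\begin{equation}\label{weights}
|\na\log\omega_\alpha|\sim d(z)^{-1},\qquad|\na^2\log\omega_\alpha|\lesssim d(z)^{-2}\qquad\text{on }B(z,cd(z)).
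\end{equation}
On $B_{1/3}$ only the root is active, and $d(z)=|z|$.

Near the origin we use a multipole. Put $l=\ld-n+2$ and write
\[\pd_y^l\Gamma=c_\ld Z,\qquad Z=(8|z|)^{-\ld}Y(\vt),\qquad Y(0)=1,\]
where $\vt$ is the angle between $z$ and $e_y$. For large $\ld$ we have $|c_\ld|\geq1$. The function $Y$ solves $Y''+(n-2)\cot\vt\,Y'+l\ld Y=0$. Its amplitude $Y_*=(Y^2+Y'^2/(l\ld))^{1/2}$ is symmetric about $\pi/2$ and satisfies
\[(\log Y_*)'=-(n-2)\cot\vt\,\frac{Y'^2}{l\ld Y_*^2}.\]
Thus $|Y|\leq Y_*\leq1$. The equation then gives $|Y'|\leq\ld^2\vt$ on $[0,\pi/2]$, so $Y\geq1/2$ for $\vt\leq1/\ld$. It follows that $|(\log Y_*)'|\lesssim\min\{\ld,1/\sin\vt\}$ and $Y_*\geq\ld^{-C}$. Set
\[\mc E=\omega^\ld+\chi\,(8|z|)^{-\ld}Y_*,\qquad \mc E_0=\min\{1,|z|^2\}\,\omega^\ld.\]
The first term of $\mc E$ is exponentially smaller than the second for $|z|\leq1/20$, and the reverse holds for $|z|\geq1/4$. The logarithms of $\ell$, $\mc E$ and $\mc E_0$ have gradients $O(1/\ell)$, so these functions are essentially constant at the scale of a wavelength.

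\begin{lemma}\label{packets}
There is a family $\mc F$ of harmonic functions on $\R^n$, compact under locally uniform convergence, with $\pd_y^2f\not\equiv0$ for all $f\in\mc F$, such that the following holds. For each tree and each large $\ld$ there is $W_0\in C^\infty(D')$, equal to $Z$ on $B_{1/30}$, with
\begin{equation}\label{packeterror}
|\Delta W_0|+\ell|\na\Delta W_0|\lesssim\ld^{-1/2}\ell^{-2}\mc E_0.
\end{equation}
Furthermore, as $\ld\to\infty$,
\begin{equation}\label{profile}
\inf_{f\in\mc F}\big\|\mc E(z)^{-1}W_0(z+\ell(z)\,\cdot\,)-f\big\|_{C^3(B_5)}\to0
\end{equation}
uniformly in the tree and in $z\in D'$.
\end{lemma}
\begin{proof}
Take a partition of unity $\chi_i$ on $D\cap\{|z|\geq1/20\}$, adapted to balls $B(o_i,\ld^{-1/2}d(o_i))$ which are centered in this set and whose doubles have bounded overlap. For each $\alpha$ active at $o_i$, choose $\zeta_{i\alpha}\in\mathbb C^n$ with
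\[\zeta_{i\alpha}\cdot\zeta_{i\alpha}=0,\qquad\re\zeta_{i\alpha}=\ld\na\log\omega_\alpha(o_i).\]
The imaginary part ranges over an $(n-2)$-sphere of radius $\sim1/\ell(o_i)$. On a fixed proportion of this sphere we have $|\zeta_{i\alpha}\cdot e_y|\gtrsim1/\ell(o_i)$, and we choose from that part. We make the choices successively, each time avoiding a bounded number of small caps. In this way we also arrange that the exponents belonging to balls whose doubles meet, together with their conjugates, are separated by $\gtrsim1/\ell(o_i)$. Define
\[W_0=\chi Z+\sum_{i,\alpha}\chi_i\,\omega_\alpha(o_i)^\ld\re e^{\zeta_{i\alpha}\cdot(z-o_i)}.\]
By~\eqref{weights} and Taylor's formula, $\omega_\alpha(o_i)^\ld|e^{\zeta_{i\alpha}\cdot(z-o_i)}|\sim\omega_\alpha(z)^\ld$ on the support of $\chi_i$. Every term of $\Delta W_0$ contains a derivative of a cutoff. A derivative of $\chi_i$ costs $\ld^{-1/2}\ell^{-1}$, and $Z$ is exponentially smaller than $\omega^\ld$ on the support of $\na\chi$. This proves~\eqref{packeterror}.

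Now consider any sequence of trees and points $z$, with $\ld\to\infty$. The rescaled functions in~\eqref{profile} and their derivatives are uniformly bounded on compact sets. Along a subsequence they converge to a harmonic function $f=f_1+f_2$, where $f_1$ comes from $\chi Z$ and $f_2$ from the sum. Let $\mc F$ be the set of all such limits. It is compact by a diagonal argument, and~\eqref{profile} holds. It remains to show that $\pd_y^2f\not\equiv0$.

The function $f_2$ is a combination of finitely many exponentials with distinct exponents, none of them orthogonal to $e_y$. So $\pd_y^2f_2\not\equiv0$ as soon as one coefficient is nonzero. If the second term of $\mc E(z)$ is $o(\mc E(z))$, then $f_1=0$. In this case some $\chi_i(z)$ is $\gtrsim1$, the index $\alpha$ with $\omega_\alpha(z)=\omega(z)$ is active at $o_i$, and the corresponding coefficient is nonzero.

Otherwise we may assume that $|z|\leq1/4$ and $z/|z|\to\hat z$. By the definition of $Y_*$, the value and the gradient of $f_1$ at the origin do not both vanish. Homogeneity gives $\hat z\cdot\na f_1=-f_1$. If $\hat z=\pm e_y$, then $\pd_y^2f_1=f_1$. If not, rotational symmetry shows that $f_1$ depends only on the coordinates in the plane spanned by $\hat z$ and $e_y$. It is then the real part of an exponential whose exponent satisfies $|\zeta\cdot e_y|=1$. In both cases $\pd_y^2f_1\not\equiv0$. On the other hand, only the root is active near $z$, so $\hat z\cdot\na f_2=-\beta f_2$ with $\beta=\lim 2|z|^2/(1-|z|^2)<1$. Hence $\pd_y^2f_2$ cannot cancel $\pd_y^2f_1$.
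\end{proof}

To remove the error we need a local right inverse. The use of a weight to obtain compact support is familiar from gluing constructions such as~\cite{Co}.

\begin{lemma}\label{local}
Let $f\in\mc F$ and $g=\pd_y^2f$. There is a linear map taking $F\in C^{1/2}$, supported in $\overline B_1$, to a pair $(\Psi,h)$ supported in $\overline B_2$, such that
\[\Delta\Psi+hg=F,\qquad\|\Psi\|_{C^{2,1/2}}+\|h\|_{C^{1/2}}\lesssim\|F\|_{C^{1/2}}.\]
\end{lemma}
\begin{proof}
By analyticity and the compactness of $\mc F$, near each point of $\overline B_2$ some directional derivative of $g$ of bounded order is bounded below. The van der Corput sublevel estimate then gives $\int_{B_2}|g|^{-c}\lesssim1$ for some $c>0$. For harmonic $v$ and any $q>0$, the value $|v(z)|^q$ is bounded by $C_q$ times the mean of $|v|^q$ over $B(z,s)$~\cite[Section 9]{FS}. Taking $q$ small and using H\"older's inequality and interior estimates, we find a constant $C_1$ such that
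\begin{equation}\label{harmonic}
|v(z)|+s|\na v(z)|\lesssim s^{-C_1}\|gv\|_{L^2(B(z,s))},\qquad s=(2-|z|)/2,
\end{equation}
for all $v$ harmonic in $B_2$.

Let $\varpi=(4-|z|^2)_+^{2C_1+6}$. By~\eqref{harmonic}, the harmonic functions on $B_2$ with $\int\varpi g^2v^2<\infty$ form a Hilbert space, on which $v\mapsto\int Fv$ is bounded. Let $v_F$ represent this functional and put $h=\varpi gv_F$. Then~\eqref{harmonic} gives $|h|+s|\na h|\lesssim s^3\|F\|_\infty$. The function $F-hg$ is orthogonal to every function harmonic near $\overline B_2$. Thus $\Psi=-\Gamma*(F-hg)$ vanishes outside $\overline B_2$, and the bound for $\Psi$ is the Schauder estimate.
\end{proof}

\begin{theorem}\label{wire}
Let $\ld\geq\ld_0(n)$. For any tree of balls with root $B_{r_0}$, $r_0\leq1$, there are $h$ and $w$, vanishing outside the union of the balls, such that
\begin{equation}\label{wireeq}
\Delta w+\pd_y(h\,\pd_yw)=-\pd_y^{l+1}\delta
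\end{equation}
and the following hold.
\begin{enumerate}[(i)]
\item $|h|\lesssim\ld^{-1/2}$ and $|h|\lesssim_\ld(|z|/r_0)^{\ld+2}$.
\item The function $w-\chi(z/r_0)\pd_y^{l+1}\Gamma$ is Lipschitz, with constant $O_\ld(r_0^{-\ld-2})$.
\item For $|\alpha|>C_0$ there are points $z_\alpha^*\in B(z_\alpha,r_\alpha/2)$. Each is joined to the points of its children by paths in $B(z_\alpha,r_\alpha/2)$ of length $O(r_\alpha)$, and $|\na w|\gtrsim10^{-\ld(|\alpha|+1)}$ within distance $cr_\alpha/\ld$ of these paths.
\end{enumerate}
In~\eqref{wireeq}, $h\,\pd_yw$ is the pointwise product, which is bounded.
\end{theorem}
\begin{proof}
By scaling we may take $r_0=1$. For functions on $D'$ we use the norm
\[\|F\|=\sup_{z\in D'}\ \ell(z)^2\mc E_0(z)^{-1}\|F(z+\ell(z)\,\cdot\,)\|_{C^{1/2}(B_1)}.\]
Decompose $F$ by a partition of unity adapted to balls $B(z,\ell(z))$ whose doubles have bounded overlap. On each ball, rescale and apply Lemma~\ref{local} with the function $f$ given by~\eqref{profile}. Summing, we obtain linear maps $\Psi(F)$ and $h(F)$. At the scale $\ell(z)$, their $C^{2,1/2}$ and $C^{1/2}$ norms are $O(\mc E_0\|F\|)$ and $O(\mc E_0\mc E^{-1}\|F\|)$ respectively. They satisfy
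\[\Delta\Psi(F)+h(F)\pd_y^2W_0=F+\mc AF,\]
where $\|\mc A\|\to0$ as $\ld\to\infty$. Since $\mc E_0\leq\mc E$, we also have $\|h(F)\pd_y^2\Psi(F')\|\lesssim\|F\|\|F'\|$. By~\eqref{packeterror} and the contraction principle, the equation
\[F=-\Delta W_0-\mc AF-h(F)\pd_y^2\Psi(F)\]
has a solution with $\|F\|\lesssim\ld^{-1/2}$. Then $h=h(F)$ satisfies (i), and $W=W_0+\Psi(F)$ solves $\Delta W+h\pd_y^2W=0$ in $D'$.

Away from the origin we have $\omega\lesssim d$, because $r_\alpha\geq2^{-|\alpha|}$. So the derivatives of $W$ of order at most two are $O_\ld(d^{\ld-2})$ there, and the extension of $W$ by zero is $C^2$ across $\pd D$. Near the origin $|\na^k\Psi|\lesssim_\ld|z|^{2-k}$ for $k\leq2$. Thus $W-\chi Z$ is $C^{1,1}$, with norm $O_\ld(1)$, and $w=c_\ld\pd_yW$ satisfies~\eqref{wireeq} and (ii).

For (iii), let $f\in\mc F$. The harmonic function $\pd_yf$ is not constant, so its critical set has dimension at most $n-2$ and does not disconnect $B_4$. Compactness now gives two uniform statements. First, $|\na\pd_yf|\gtrsim1$ somewhere in $B_1$. Second, any two points of $\overline B_3$ where $|\na\pd_yf|\gtrsim1$ are joined in $B_4$ by a path of bounded length, on a uniform neighborhood of which $|\na\pd_yf|\gtrsim1$. By~\eqref{profile} and the bound for $\Psi$, both statements pass to the rescalings of $W$ when $\ld$ is large. On the segment from $z_\alpha$ to the center of a child we have $\ell\sim r_\alpha/\ld$ and $\omega\geq10^{-|\alpha|-1}$. Apply the first statement at points of this segment spaced about $\ell/2$ apart, including the endpoints, and join consecutive points using the second.
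\end{proof}

\section{Layers}
We now fit many wires into one layer. The count behind the next lemma is the one that governs the realization of networks in space~\cite{KB}. A \emph{box of generation $q$} is one of the pieces obtained by cutting each period of $\Sigma$ into $2^q$ equal parts.

\begin{lemma}\label{routing}
Let $N$ be large and $1\leq q_0\lesssim\log N$. A layer of order $N$ contains $P\leq N^n$ disjoint trees of balls, compactly contained in $\{\tau/2<t<T\}$, with the following properties.
\begin{enumerate}[(i)]
\item All vertices satisfy $|\alpha|\leq N^{1-40\theta}$ and $r_\alpha\geq2^{-q_0}/N$.
\item The roots are centered at points $z_i=(x_i,y_i,\tau)$, where the $x_i$ form a uniform grid with more than $2N$ points in each direction.
\item Each tree has a connected subtree in $\{t>T-2\tau\}$ which includes, for every box $Q$ of generation $q_0$, a ball contained in $Q\times(T-2^{1-q_0}\tau,T)$.
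\end{enumerate}
\end{lemma}
\begin{proof}
Use coordinates $\xi\in(\R/\Z)^{n-1}$ on $\Sigma$. Let $M_0=\lceil(2N+1)^{1/(n-1)}\rceil$ and $M=M_0^{n-2}$, so that $M\leq N^{1-100\theta}$. We label the trees by $i\in\{0,\dots,M-1\}^{n-1}$, and first draw them using segments parallel to the axes. Put
\[I_q(k)=2^{-q}\big(\Z+(k+\tfrac12)/M\big).\]

Let $d_1,\dots,d_{n-2}$ be the digits of $i_{n-1}$ in base $M_0$. Tree $i$ starts at height $\tau$, at the point
\[\xi_\nu=(i_\nu+d_\nu/M_0)/M\quad(\nu\leq n-2),\qquad\xi_{n-1}=(i_{n-1}+\tfrac12)/M.\]
This gives (ii). The tree moves horizontally, one coordinate at a time, to the point $\prod_\nu I_0(i_\nu)$, and then rises to height $T-\tau$.

Suppose that at some height each tree consists of vertical segments over $\prod_\nu I_{q_\nu}(i_\nu)$, where the $q_\nu\in\{q,q+1\}$ do not depend on $i$. We increase one index $q_\nu$ from $q$ to $q+1$ within a slab of thickness $H=2^{-q-1}\tau/(n-1)$, as follows. Each vertical segment of tree $i$ stops at height $(i_\nu+\frac12)H/M$ above the bottom of the slab. It steps aside by $2^{-q}/(8M)$ in one fixed coordinate other than $\xi_\nu$. It then runs in both directions parallel to the $\xi_\nu$ axis, to the two points of $I_{q+1}(i_\nu)$ in the same dyadic interval of length $2^{-q}$. At each of these it steps back and continues upward.

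No collisions occur. The old and new vertical segments lie at odd multiples of $2^{-q-1}/M$ and $2^{-q-2}/M$ respectively, so they avoid each other and each other's sidesteps. The long runs avoid all vertical segments because of the sidestep. Runs of different trees in the same vertical plane are at different heights. After doing this for all $\nu$ and for $q=0,\dots,q_0-1$, we are at height $T-2^{-q_0}\tau$, and each tree has an endpoint over every box of generation $q_0$.

At stage $q$, segments that do not touch are separated by $\gtrsim2^{-q}\tau/M\geq2^{-q}N^{-1+80\theta}$. The initial portions of different trees are separated as at stage $0$, and each is monotone in every coordinate. At stage $q$ we place balls of radius $r=2^{-q}N^{-1+50\theta}$ along the segments, with centers between $r/8$ and $r/4$ apart in arclength and including the branch points. The initial portions are counted in stage $0$. This produces disjoint trees of balls. A path from the root has length $O(2^{-q}N^\theta)$ in stage $q$, so it contains $O(q_0N^{1-49\theta})$ balls in all.
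\end{proof}

Fix $\ld\geq\ld_0$ and put $b=1/(100\ld)$. A \emph{control} for a layer of order $N$ is a family $p=(p_\vp)$, indexed by the modes of degree at most $N$, with $p_\vp\in X$ and $\|p_\vp\|\leq E^{1+b}$. The next theorem produces a layer which lets each mode pass, and emits in response a prescribed charge on the top face.

\begin{theorem}\label{layer}
Let $N\geq N_0(\ld)$. On any layer of order $N$ there is a symmetric matrix field $\sigma(p)$, depending affinely on the control $p$, such that $|\sigma(p)-I|\lesssim\ld^{-1/2}$, $\sigma(p)=I$ in the gap, and the following holds.

Let $u=f(t)\vp(x)$ be harmonic, where $\vp$ is a mode of degree at most $N$. Put $A=-f'(\tau)$, and suppose that $A>0$ and $|f(\tau)|\leq NA$. Then there is a Lipschitz function $U$, independent of $p$ and equal to $u$ in the gap and near the top face, with $|\na(U-u)|\leq E^{1/2}A$ and
\begin{equation}\label{layerest}
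\Big|\int(\sigma(p)\na U-\na u)\cdot\na v-A\int_\Sigma p_\vp\,v(\cdot,T)\Big|\leq K^{-2}R\,\|\na v\|_2
\end{equation}
for all $v\in H^1$. Here
\begin{equation}\label{Rdef}
R=E^b\max\Big\{EA,\ \sup_{t=T}|\na u|\Big\}.
\end{equation}
\end{theorem}
\begin{proof}
We write $\lessapprox$ for an inequality that holds up to a factor $\exp(N^{1-10\theta})$ when $N\geq N_0(\ld)$. This absorbs constants depending on $\ld$, powers $N^{O(\ld)}$, the attenuation $10^{\ld(|\alpha|+1)}$ of a wire, and $e^{2\hat k\tau}$. It is in turn much smaller than $K^{-2}E^{-b}$. By homogeneity we may assume that $A=1$.

Apply Lemma~\ref{routing}, with $q_0$ to be chosen, and let $h_i,w_i$ be given by Theorem~\ref{wire} for the $i$th tree. We will take
\[\sigma(p)=I+h\,e_y\otimes e_y+H+G(p),\qquad h=\sum_ih_i.\]
The term $H$ feeds the wires and the term $G$ produces the emission. The term containing $h$ does not act on $u$, because $\pd_yu=0$.

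\emph{Feeding the wires.} Let $\eta=E^{4b}$ and $a=E^{1-2b}$. Write $\kappa^i=\kappa_\eta(\cdot-z_i)$, and define
\[H=a\sum_i\pd_y^l\kappa^i\,(e_t\otimes e_y+e_y\otimes e_t).\]
Since $u$ is independent of $y$,
\begin{equation}\label{reader}
\Div(H\na u)=a\sum_i\pd_y^{l+1}(\kappa^i\pd_tu).
\end{equation}
Let $c_i=\pd_tu(z_i)=-\vp(x_i)$, let $\chi^i$ be the cutoff in Theorem~\ref{wire}(ii) for the $i$th tree, and set
\[g_i=\pd_y^{l+1}\Gamma*(\kappa^i\pd_tu-c_i\delta_{z_i}),\qquad U=u+a\sum_i(c_iw_i+\chi^ig_i).\]
The singularities at $z_i$ cancel, so $U$ is Lipschitz. The hypothesis on $f(\tau)$ gives $|\pd_tu|\leq2$ on the support of $\kappa^i$. Hence
\begin{equation}\label{smallH}
|H|+|\na(U-u)|\lessapprox a\eta^{-\ld-2}\leq E^{9/10}.
\end{equation}
By the mean value property, the measure $\kappa^i\pd_tu-c_i\delta_{z_i}$ has total mass zero. It follows that
\[|\na^kg_i|\lesssim_\ld\eta\,|z-z_i|^{-\ld-2-k},\qquad k=0,1.\]

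By~\eqref{wireeq} and~\eqref{reader}, the divergence of the compactly supported field $H\na u+(I+h\,e_y\otimes e_y)\na(U-u)$ is
\[a\sum_i\Big([\Delta,\chi^i]g_i+\pd_y\big(h_i\pd_y(\chi^ig_i)\big)\Big).\]
The function $[\Delta,\chi^i]g_i$ has integral zero and is $\lessapprox\eta$. Theorem~\ref{wire}(i) gives $|h_i\pd_y(\chi^ig_i)|\lessapprox\eta/|z-z_i|$, which is square integrable. So this field contributes $\lessapprox a\eta\|\na v\|_2=E^{1+2b}\|\na v\|_2$ to~\eqref{layerest}. By~\eqref{smallH}, the contribution of $H\na(U-u)$ is smaller still.

\emph{Emission.} Put $p^i=-2P^{-1}\sum_{\vp'}\vp'(x_i)p_{\vp'}$, where the sum is over the modes of degree at most $N$. These modes are orthogonal on the grid $\{x_i\}$, so
\begin{equation}\label{sampling}
\sum_ic_ip^i=p_\vp.
\end{equation}
Fix $i$. For each box $Q$ of generation $q_0$, let $z_Q$ be the point $z_\alpha^*$ of the ball in Lemma~\ref{routing}(iii). Join one fixed point $z^*_\alpha$ of the subtree to each $z_Q$, using the paths of Theorem~\ref{wire}(iii). Let $J_Q$ be the unit current along this route, convolved with $\kappa_\varrho$, where $\varrho=2^{-q_0}N^{-2}$. Set $J_i=\sum_Q(\int_Qp^i)J_Q$. Then $|J_i|\lessapprox E^{1+b}$. Since $p^i$ has mean zero,
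\[\int J_i\cdot\na v=\sum_Q\Big(\int_Qp^i\Big)(\kappa_\varrho*v)(z_Q).\]
After a dilation by $2^{q_0}$, the radius $\varrho$ and the sides of $Q'=Q\times(T-2^{1-q_0}\tau,T)$ lie between $N^{-2}$ and $N$. The trace and Poincar\'e inequalities therefore give
\[\|v(\cdot,T)-(\kappa_\varrho*v)(z_Q)\|_{L^2(Q)}\leq N^C2^{-q_0/2}\|\na v\|_{L^2(Q')}.\]
We sum over $Q$ and $i$ and use~\eqref{sampling}. For a suitable $q_0\lesssim\log N$ we obtain
\begin{equation}\label{emission}
\Big|\sum_ic_i\int J_i\cdot\na v-\int_\Sigma p_\vp\,v(\cdot,T)\Big|\leq\tfrac12K^{-2}E^{1+b}\|\na v\|_2.
\end{equation}

On the support of $J_i$ we have $|\na w_i|^{-1}\lessapprox1$. There we define
\[G=\frac1a\bigg(\frac{J_i\otimes\na w_i+\na w_i\otimes J_i}{|\na w_i|^2}-\frac{(J_i\cdot\na w_i)\,\na w_i\otimes\na w_i}{|\na w_i|^4}\bigg),\]
and we set $G=0$ off these supports. This matrix is symmetric, linear in $p$ and independent of $u$, and $|G|\lessapprox E^{3b}$. We have $G\na(U-u)=\sum c_iJ_i$, which is the field in~\eqref{emission}. Finally, $G$ is supported in $\{t>T-2\tau\}$, so $|G\na u|\lessapprox E^{3b}\sup_{t=T}|\na u|$. This accounts for all the terms of $\sigma\na U-\na u$.
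\end{proof}

\section{Snowflakes}
Next we arrange flat layers around a set of positive capacity. We need the following form of the Nash--Kuiper theorem. We denote the Euclidean metric by $\mathsf e$.

\begin{theorem}[\cite{Na,Ku}]\label{NK}
Let $(\Sigma,\mathsf g)$ be a flat torus of dimension $d$, and let $f:\Sigma\to\R^{d+1}$ be a $C^1$ embedding with $f^*\mathsf e<\mathsf g$. Then $f$ is a uniform limit of $C^1$ isometric embeddings $\tilde f$. If $f^*\mathsf e\geq(1-\delta)\mathsf g$ with $\delta$ small, they can be chosen with $|d\tilde f-df|\lesssim_d\delta^{1/2}$.
\end{theorem}

The last assertion is the $C^1$ estimate in the usual proof; see~\cite[Section 3]{CDS}. There the metric defect is a sum of terms $a^2\,d\xi\otimes d\xi$, boundedly many at each point. Each is removed, up to an arbitrarily small error, by a corrugation that changes $df$ by $O(|a|)$. On a flat torus one can use isometric charts with bounded overlap, so the constant depends only on $d$.

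We extend maps off a torus using an elementary fact. If $\mathbf n$ is a continuous vector-valued function on $\Sigma$, then
\begin{equation}\label{extension}
t\,(\kappa_{|t|}*\mathbf n)
\end{equation}
is $C^1$ on $\Sigma\times\R$. Its gradient is $O(\|\mathbf n\|_\infty)$, and its differential at $t=0$ is $\mathbf n\,dt$.

Let $\T=\R/2\pi\Z$. On $\T^{n-2}\times\R^2$ we use the coordinates $x=(x_1,x')$ and $\zeta=(\rho\cos y,\rho\sin y)$. The next lemma is an explicit instance of the snowflake embeddings studied in~\cite{DT}.

\begin{lemma}\label{snow}
There is a nonincreasing function $L$, with $\log^2(1/\rho)\leq L(\rho)\leq\log^3(1/\rho)$ for small $\rho$ and $L(\rho/2)/L(\rho)\to1$ as $\rho\to0$, for which the following holds. There is a continuous injective map $F_0$ from a neighborhood of $\{\rho=0\}$ into $\R^n$, which is $C^1$ for $\rho>0$ and satisfies
\[F_0^*\mathsf e=(1+o(1))\big(L(\rho)^2dx_1^2+|dx'|^2+|d\zeta|^2\big)\qquad\text{as }\rho\to0,\]
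in the sense of quadratic forms.
\end{lemma}
\begin{proof}
First let $n=3$. For $q\geq q_1$, with $q_1$ large, put $\nu_q=(q!)^2$ and $\varrho_q=q^3/\nu_q$. Set $L=q^3$ on $(\varrho_{q+1},\varrho_q]$. Since $\log(1/\varrho_q)\sim q\log q$, this function has the stated properties. Choose $\beta_q\sim q^{-1/2}$ so that the mean of $e^{i\beta_q\cos s}$ is $q^3/(q+1)^3$, and define
\[\vt_{q_1}(x)=x,\qquad\vt_{q+1}(x)=\vt_q(x)+\beta_q\cos(\nu_{q+1}x).\]
The function $q^3e^{i\vt_q}$ changes sign under $x\mapsto x+\pi$. So it has a primitive $c_q:\T\to\mathbb C$ with mean zero.

We have $c_{q+1}'-c_q'=(q+1)^3e^{i\vt_q(x)}g(\nu_{q+1}x)$, where $g$ has mean zero and its Fourier coefficients have absolute sum $O(\beta_q)$. The function $e^{i\vt_q}$ is bounded on the strip $|\operatorname{Im}x|\leq1/\nu_q$, so its $k$th derivative is $O(k!\,\nu_q^k)$. Integrating by parts $m=\nu_{q+1}/\nu_q=(q+1)^2$ times, we find
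\[|c_{q+1}-c_q|\lesssim q^3\beta_q\Big(\nu_{q+1}^{-1}\sum_{k<m}\frac{k!}{m^k}+\frac{m!}{m^m}\Big)\lesssim\beta_q\varrho_{q+1}.\]
Let $G_q=c_q(x)+i\zeta_1e^{i\vt_q(x)}$. Then
\begin{equation}\label{snowest}
|G_{q+1}-G_q|\lesssim\beta_q(\varrho_{q+1}+\rho),\qquad|\vt_q'|\lesssim\beta_q\nu_q.
\end{equation}
Set $G=G_q$ for $2\varrho_{q+1}\leq\rho\leq\varrho_q$. For $\varrho_{q+1}\leq\rho\leq2\varrho_{q+1}$, interpolate between $G_{q+1}$ and $G_q$ with a cutoff in $\rho/\varrho_{q+1}$. Put $G=\lim c_q$ at $\rho=0$, and let $F_0=(G,\zeta_2)$.

Let $\varrho_{q+1}<r\leq\varrho_q$, and consider the region $\{q^3|x-x_0|\leq2r,\ \rho\leq2r\}$ with the metric $q^6dx^2+|d\zeta|^2$. By~\eqref{snowest}, on this region $F_0$ is within $O(\beta_qr)$ of the isometry
\[\big(c_q(x_0)+e^{i\vt_q(x_0)}(q^3(x-x_0)+i\zeta_1),\ \zeta_2\big).\]
Where $\rho\geq r/2$, the differentials of these maps differ by $O(\beta_q)$. This gives the asymptotics of $F_0^*\mathsf e$.

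For injectivity, take distinct points $(x_0,\zeta)$ and $(x,\zeta')$. If $q_1^3|x-x_0|\geq\varrho_{q_1}$, their images differ because $F_0$ is within $O(\beta_{q_1}\varrho_{q_1})$ of tubular coordinates around a round circle. Otherwise, choose $r$ with $r\leq\max\{L(r)|x-x_0|,|\zeta|,|\zeta'|\}\leq2r$. If the points are at least $r/2$ apart in the above metric, the first comparison separates their images. If they are closer, the segment between them lies in $\{\rho\geq r/2\}$, and the second comparison applies.

For $n>3$, Theorem~\ref{NK} gives a $C^1$ isometric embedding of $\T^{n-3}$ in $\R^{n-2}$. Adding~\eqref{extension}, with $\mathbf n$ its unit normal, we get a $C^1$ embedding $G'$ of a thin collar whose differential is isometric on $\T^{n-3}\times\{0\}$. We take $F_0=(G(x_1,\zeta),G'(x',\zeta_2))$.
\end{proof}

Let $S_j=\{1/(j+1)<\rho<1/j\}$. Infinitely many layers will accumulate at the outer face of each $S_j$. To obtain a continuous conductivity, we need the distortion to vanish exactly there.

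\begin{lemma}\label{geometry}
There are numbers $\delta_j\to0$ and a continuous injective map $F$ from a neighborhood of $\{\rho=0\}$ into $\R^n$, which is $C^1$ for $\rho>0$, with the following property. For the flat metrics
\[\mathsf g_j=(1+\delta_j)^2\big(L(1/j)^2dx_1^2+|dx'|^2+j^{-2}dy^2\big)+d\rho^2\]
we have $F^*\mathsf e=(1+o(1))\mathsf g_j$ on $S_j$ as $j\to\infty$. For large $j$ we have $F^*\mathsf e=\mathsf g_j$ at every point of $\{\rho=1/j\}$.
\end{lemma}
\begin{proof}
Let $f$ be the restriction of $F_0$ to $\{\rho=1/j\}$. If $\delta_j\to0$ slowly enough, then $f$ is strictly short for $\mathsf g_j$, with defect $O(\delta_j)$. Let $\tilde f$ be given by Theorem~\ref{NK}. One of its unit normals has the form $\pd_\rho F_0+\mathbf n$ with $|\mathbf n|\lesssim\delta_j^{1/2}$. With $t=\rho-1/j$, we put
\[F=F_0+\chi(t/t_j)\big(\tilde f-f+t\,(\kappa_{|t|}*\mathbf n)\big)\]
near $\rho=1/j$, where $\chi$ is a cutoff in one variable. We first take $t_j$ very small, and then choose $\tilde f$ with $|\tilde f-f|\leq t_j\delta_j$. Then $|dF-dF_0|\lesssim\delta_j^{1/2}$, and $dF$ is isometric at $t=0$. On the collar, $F_0^{-1}\circ F$ is $C^1$-close to the identity, and it equals the identity near the boundary. So it is a diffeomorphism of the collar, and $F$ is injective.
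\end{proof}

Let $\mc C=F(\{\rho=0\})$, and let $\mu$ be the image of $dx$ on $\mc C$. We regard modes as functions on $\mc C$. If $B$ is a small ball of radius $r$, then $F$ maps the set $\{F(x,0)\in B,\ \rho<r\}$ injectively into $3B$. Comparing volumes gives
\begin{equation}\label{kato}
\mu(B)\lesssim r^{n-2}/L(r)\leq r^{n-2}\log^{-2}(1/r).
\end{equation}
Also, $\mc C$ is covered by $O(L(r)r^{2-n})$ balls of radius $r$. So it has zero $(n-1)$-dimensional measure and is removable for $H^1$ functions.

\section{Flux estimates}
Fix a small $\epsilon>0$. We choose $j_0$ large, then choose a much larger integer $N_{j_0-1}$, and set
\[N_j=\lceil N_{j-1}^{1+3\theta}\rceil,\qquad N_{j,m}=N_j^{(100n)^m}\qquad(j\geq j_0,\ m\geq0).\]
In particular $j^{10}\leq N_j^\theta$ and $N_{j-1}\geq N_j^{1-3\theta}$. We work in the solid torus $\mc T=F(\{\rho<1/j_0\})$. The words \emph{above} and \emph{below} refer to the coordinate $\rho$.

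Cut $(S_j,\mathsf g_j)$, from the bottom up, into layers $s=(j,m)$ with $m=0,1,\dots$. For $m\geq1$ the thickness is $1/N_{j,m-1}$, and the layer $(j,0)$ takes up the rest. Then $s$ is a layer of order $N_s=N_{j,m}$. We attach the subscript $s$ to its parameters, write $\Sigma_s=\{\rho=\rho_s\}$ for its top face, and put $s'=(j,m+1)$. Note that $K_s=N_{s'}^3$.

In each layer we apply Theorem~\ref{layer}, with $\ld_s$ the largest integer $\ld\leq\log N_s$ such that $N_0(\ld)\leq N_s$. We transfer the resulting matrices to $\mc T$ by the rule $\sigma\mapsto dF\,\sigma\,dF^T/|\det dF|$, which preserves $\int\sigma\na u\cdot\na v$, and we keep the same names for them. By Lemma~\ref{geometry}, for all controls,
\begin{equation}\label{contrast}
|\sigma-I|\leq\epsilon_s\leq\epsilon\ \text{ on layer }s,\qquad\epsilon_s\to0,
\end{equation}
where the limit is along any enumeration of the layers.

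A \emph{source} is a mode of degree greater than $N_{j_0-1}$. It has \emph{generation} $j$ if its degree lies in $(N_{j-1},N_j]$. Fix a source $\vp$ of generation $j$, and write $N=N_j$. We first describe the field $u$ that we want it to produce. In each layer $s$ below $\rho=1/j$ this field will satisfy the hypotheses of Theorem~\ref{layer}, and $A_s,R_s$ will denote the corresponding numbers $A,R$.

Above $\rho=1/j$ we set $u=0$. In the layer $s=(j,m)$ we use the mode $\vp_m(x)=\vp(N_sx/N)$, whose frequency we call $\hat k_m$, and we set
\[u=a_me^{-\hat k_mt}\vp_m,\qquad a_0=1,\qquad a_{m+1}=E_s^2A_s.\]
Here $t$ is measured from the bottom of the layer. We have $\hat k_mT_s\geq N_s^{1-7\theta/2}$, so $|u|$ and $|\na u|$ are at most $E_s^2A_s$ on the lower side of $\Sigma_s$. Induction gives $A_s\geq E_s^{1/2}$. Hence
\begin{equation}\label{own}
R_s=E_s^{1+b_s}A_s\geq E_s^2,\qquad R_{s'}\leq A_{s'}\leq E_s^{1/4}R_s\qquad(s=(j,m)).
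\end{equation}

Below the layer $(j,0)$ we continue $u=f(\rho)\vp$ as a solution for the piecewise flat metric. Let $V\sim\rho L(\rho)$ be the volume density, and put $J=-Vf'$. Then $f$ and $J$ are continuous, and
\[f'=-J/V,\qquad J'=-V\hat k^2f,\qquad\int_0^{1/j_0}\frac{d\rho}V\lesssim1.\]
The convergence of this integral is what the snowflake provides. Both $f$ and $J$ increase as $\rho$ decreases, and both are at least one. Thus $f\leq1+CJ\lesssim|f'|$, as Theorem~\ref{layer} requires. Gronwall's inequality gives $Nf+J\leq e^{CN}$. In particular, $u$ is bounded and has finite energy.

Let $s_*=(j+1,0)$, and call the other layers below $(j,0)$ \emph{remote}. In every layer below $(j,0)$ we have $R_s\leq E_s^{b_s}N_se^{CN}$. A remote layer has $N_s\geq N^{(1+3\theta)^2}$, and so $N_s^{1-4\theta}\geq N^{1+3\theta/2}$. Therefore
\begin{equation}\label{remote}
\sum_{s\text{ remote}}R_s\leq\exp(-N^{1+\theta}),\qquad R_{s_*}\leq e^{CN}.
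\end{equation}
The layer $s_*$ may disturb $u$ appreciably, and in that case we must correct the disturbance there. Define
\[\mc S(\vp)=\begin{cases}\{(j,m):m\geq0\}&\text{if }R_{s_*}\leq R_{(j,0)},\\ \{(j,m):m\geq0\}\cup\{s_*\}&\text{if }R_{s_*}>R_{(j,0)}.\end{cases}\]
The face $\Sigma_{s_*}$ is within $2/N_{j+1}$ of the layer $(j,0)$, so $|\na u|\lesssim N$ on it. Moreover $CNE_{s_*}^{b_{s_*}}\leq E_{(j,0)}^2\leq R_{(j,0)}$. So if $s_*\in\mc S(\vp)$, the maximum in~\eqref{Rdef} is attained by the first entry. Together with~\eqref{own}, this shows that
\begin{equation}\label{RA}
R_s=E_s^{1+b_s}A_s\qquad\text{for all }s\in\mc S(\vp).
\end{equation}

Our unknown is a family $p=(p_{\vp,s})$, indexed by all sources $\vp$ and all $s\in\mc S(\vp)$, with $p_{\vp,s}\in X_s$ and $\|p_{\vp,s}\|\leq E_s^{1+b_s}$. These families form a convex set $\mc P$, which is compact and metrizable in the product topology. In a given layer $s$, different sources use different modes. We take the control that assigns $p_{\vp,s}$ to the mode used by $\vp$ whenever $s\in\mc S(\vp)$, and zero to all other modes. This defines a matrix field $\sigma(p)$ on $\mc T$.

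For $g\in X_s$ put $\tilde g=(1-K_s|\rho-\rho_s|)_+\,g$, so that $\|\na\tilde g\|_2\lesssim K_s^{1/2}\|g\|$.

\begin{lemma}\label{ansatz}
The functional $\mc L(v)=2\pi J(0)\int v\vp\,d\mu$ extends continuously to $H^1(\mc T)$. There is $U\in H^1(\mc T)$, independent of $p$ and zero above $\rho=1/j$, such that
\begin{equation}\label{global}
\int_{\mc T}\sigma(p)\na U\cdot\na v=\mc L(v)+\sum_{s\in\mc S(\vp)}A_s\int_{\Sigma_s}p_{\vp,s}v+\sum_s\Err_s(v).
\end{equation}
The last sum is over the layers below $\rho=1/j$, and $|\Err_s(v)|\lesssim K_s^{-2}R_s\|\na v\|_{L^2(s)}$.
\end{lemma}
\begin{proof}
In each layer, replace $u$ by the function given by Theorem~\ref{layer}. For $s=(j,m)$, the jumps of $u$ and $\pd_\rho u$ across $\Sigma_s$ belong to $X_s$ and are $O(K_sE_s^2A_s)$ pointwise. Remove the jump $g$ of $u$ by adding the part of $\tilde g$ below $\Sigma_s$. The corrections are summable in $H^1$, and $\mc C$ is removable, so we obtain $U\in H^1(\mc T)$.

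Let $v$ be smooth on $\R^n$, and integrate $\na u\cdot\na v$ by parts. The boundary term at $\rho\to0$ is $\mc L(v)$. The others come from the jumps of $\pd_\rho u$. These terms and the added functions $\tilde g$ contribute $O(K_s^3E_s^2A_s)\|\na v\|_{L^2(s)}$, which we include in $\Err_s$. Now~\eqref{global} follows from~\eqref{layerest}. All its terms other than $\mc L$ are bounded on $H^1(\mc T)$, so $\mc L$ is bounded as well.
\end{proof}

Let $\mc V$ be the space of $v\in H^1(\mc T)$ whose trace on $\Sigma_s$ is orthogonal to $X_s$ for every $s\in\mc S(\vp)$. It contains the constants. For any symmetric matrix field $\sigma$ on $\mc T$ with $|\sigma-I|\leq1/2$, there is a function $w\in U+\mc V$, unique up to a constant, such that
\begin{equation}\label{constrained}
\int_{\mc T}\sigma\na w\cdot\na v=\mc L(v)\qquad(v\in\mc V).
\end{equation}
The trace on $\rho=1/j$ of a function in $\mc V$ has no nonzero frequencies, since $K_{(j,m)}\to\infty$. Hence $w$ is constant above $\rho=1/j$, and it does not depend on the values of $\sigma$ there.

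The constraints leave charges on the faces $\Sigma_s$. To measure them, we define the one-sided fluxes $\Phi^\pm_{\vp,s}(\sigma)\in X_s$, for $s\in\mc S(\vp)$, by
\[A_s\int_{\Sigma_s}\Phi^\pm_{\vp,s}\,g=\int_{\pm(\rho-\rho_s)>0}\sigma\na w\cdot\na\tilde g\qquad(g\in X_s).\]
Our aim is to make $\Phi^++\Phi^-$ vanish. First we show that errors hardly pass through a constrained face.

\begin{lemma}\label{damping}
Let $s\in\mc S(\vp)$, and suppose that in the gap of $s'$ the matrix $\sigma$ is the identity for the flat metric. Suppose that $\psi\in\mc V$ satisfies $\int\sigma\na\psi\cdot\na v=0$ for all $v\in\mc V$ that vanish below $\Sigma_s$. Then the $L^2$ norm of $\na\psi$ above this gap is at most $\exp(-N_{s'}^2)\|\na\psi\|_2$.
\end{lemma}
\begin{proof}
Subtracting a constant, we may assume that the trace of $\psi$ on $\Sigma_s$ contains only frequencies larger than $K_s$. Let $\psi_1$ be its decaying harmonic extension to the flat half-cylinder $t>0$. Then $\|\na\psi_1\|_2\lesssim\|\na\psi\|_2$. Let $\chi_1(t)$ be a cutoff equal to one for $t<\tau_{s'}/4$ and to zero for $t>\tau_{s'}/2$. The function $v$ that equals $\psi-\chi_1\psi_1$ above $\Sigma_s$ and zero below belongs to $\mc V$. Using it as a test function, we get
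\[\int\sigma\na v\cdot\na v=\int([\Delta,\chi_1]\psi_1)\,v\lesssim\tau_{s'}^{-2}e^{-K_s\tau_{s'}/4}\|\na\psi\|_2\|\na v\|_2.\]
Since $v=\psi$ above the gap and $K_s\tau_{s'}=N_{s'}^{3-20\theta}$, the lemma follows.
\end{proof}

\begin{lemma}\label{flux}
For $\sigma=\sigma(p)$, $p\in\mc P$ and $s\in\mc S(\vp)$ we have
\[\|\Phi^+_{\vp,s}+\Phi^-_{\vp,s}-p_{\vp,s}\|\leq\tfrac12E_s^{1+b_s}.\]
If $s=(j,m)$, then also $\|\Phi^+_{\vp,s}\|\leq\frac12$.
\end{lemma}
\begin{proof}
By~\eqref{global}, up to a constant we have $U-w=\sum_{s_1}\psi_{s_1}$, where $\psi_{s_1}\in\mc V$ solves $\int\sigma\na\psi_{s_1}\cdot\na v=\Err_{s_1}(v)$ for $v\in\mc V$. Thus $\|\na\psi_{s_1}\|_2\lesssim K_{s_1}^{-2}R_{s_1}$. We claim that
\begin{equation}\label{near}
\|\na(U-w)\|_{L^2(|\rho-\rho_s|<1/K_s)}\leq K_s^{-1}R_s.
\end{equation}

Suppose first that $s$ is the lowest member of $\mc S(\vp)$. Then $R_s=\max\{R_{s_*},R_{(j,0)}\}$. By~\eqref{own} and~\eqref{remote}, the sum of all the norms $\|\na\psi_{s_1}\|_2$ is $O(K_{(j,0)}^{-2}R_s)$. This gives~\eqref{near}, because $K_s\leq K_{(j,0)}^{3/2}$.

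Otherwise, let $s_0$ be the member of $\mc S(\vp)$ preceding $s$. The terms with $s_1$ below $\Sigma_{s_0}$ have total norm at most $e^{CN}$. Since $N_{s_0'}\geq N_s$, Lemma~\ref{damping} shows that they contribute at most $\exp(CN-N_s^2)$ to~\eqref{near}. This is much smaller than $K_s^{-2}E_s^2$. The remaining layers are $s$, the layers above it, and, if $s=(j,0)$, some remote layers. By~\eqref{own} and~\eqref{remote} they contribute $O(K_s^{-2}R_s)$. This proves the claim.

Now take $v=\tilde g$ in~\eqref{global}. Only $\Err_s$ and $\Err_{s'}$ appear, and $R_{s'}\leq R_s$. Together with~\eqref{near}, this gives
\[A_s\|\Phi^+_{\vp,s}+\Phi^-_{\vp,s}-p_{\vp,s}\|\lesssim K_s^{-1/2}R_s,\]
and the first assertion follows from~\eqref{RA}. The second follows from~\eqref{near} and the bound $|\na U|\lesssim K_sE_s^2A_s$ in the gap of $s'$.
\end{proof}

\section{Homogenization}
We use the following standard facts about $H$-convergence of symmetric matrix fields with fixed ellipticity bounds~\cite[Chapter 1]{Al}. It is metrizable and is implied by convergence in $L^1$. Limits are not changed by perturbations that tend to zero uniformly. If $\sigma_\nu$ $H$-converges to $\sigma$, $w_\nu\rightharpoonup w$ in $H^1$, and $\Div(\sigma_\nu\na w_\nu)=0$, then $\sigma_\nu\na w_\nu\rightharpoonup\sigma\na w$ in $L^2$. Finally, if $\sigma$ and $a$ are continuous, $|a|\leq1/2$, and $\xi$ is a unit vector, then
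\begin{equation}\label{laminate}
(1+a\cos(\nu\xi\cdot z))\,\sigma\ \xrightarrow{\ H\ }\ \sigma-\big(1-\sqrt{1-a^2}\big)\frac{\sigma\xi\otimes\sigma\xi}{\sigma\xi\cdot\xi}\qquad\text{as }\nu\to\infty.
\end{equation}

Marino and Spagnolo~\cite{MS} showed that every matrix conductivity is a limit of scalar ones. We need a version with small contrast and with parameters.

\begin{lemma}\label{scalar}
Let $\mc O$ be a bounded open set. Let $p\mapsto\sigma(p)$ be a continuous map from $\mc P$ to symmetric matrix fields in $L^\infty(\mc O)$, with $|\sigma(p)-I|\leq\delta$ and $\delta$ small. Then there are continuous maps $\gamma_\nu:\mc P\to1+C_c(\mc O)$, with $|\gamma_\nu-1|\lesssim\delta^{1/2}$, such that $\gamma_\nu(p)I$ $H$-converges to $\sigma(p)$ uniformly in $p$.
\end{lemma}
\begin{proof}
Cutting off and mollifying, we may assume that $\sigma(p)-I$ is continuous and supported in a fixed compact subset of $\mc O$. Let $\xi_1,\dots,\xi_k$, with $k=n(n+1)/2$, be the edge directions of a regular simplex. The matrices $\xi_i\otimes\xi_i$ form a basis of the symmetric matrices, and their sum is a multiple of $I$. For $t\in\R^k$ define
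\[\Theta_0=I,\qquad\Theta_i=\Theta_{i-1}-t_i\frac{\Theta_{i-1}\xi_i\otimes\Theta_{i-1}\xi_i}{\Theta_{i-1}\xi_i\cdot\xi_i}.\]
Then $\Theta_k=I-\sum t_i\,\xi_i\otimes\xi_i+O(|t|^2)$, so $t\mapsto\Theta_k$ is a diffeomorphism near zero. Put $\beta=1+C|\sigma-I|$ with $C$ large. We can then write $\sigma=\beta\,\Theta_k(t)$, where $t$ is continuous in $(z,p)$, vanishes where $\sigma=I$, and satisfies $0\leq t_i\lesssim\delta$.

Define $a_i\geq0$ by $1-\sqrt{1-a_i^2}=t_i$, so that $a_i\lesssim\delta^{1/2}$. By~\eqref{laminate}, $\beta\Theta_k$ is approximated by $\beta(1+a_k\cos(\nu_k\xi_k\cdot z))\Theta_{k-1}$. The approximation is uniform in $p$ because $\mc P$ is compact. We fix $\nu_k$ and repeat the argument with the new scalar factor. After $k$ steps we reach the scalar function $\beta\prod_i(1+a_i\cos(\nu_i\xi_i\cdot z))$.
\end{proof}

The preceding sections combine to give the following theorem.

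\begin{theorem}\label{hidden}
There is a continuous scalar function $\gamma$ on $\R^n$, with $\gamma=1$ outside $\mc T$ and $|\gamma-1|\lesssim\epsilon^{1/2}$, such that the following holds. For all but finitely many modes $\vp$ there is $w_\vp\in H^1(\R^n)$, vanishing outside $\mc T$, with
\[-\Div(\gamma\na w_\vp)=\vp\mu.\]
\end{theorem}
\begin{proof}
Enumerate the layers as $s_1,s_2,\dots$. At step $i$ we replace $\sigma(p)$ in the layer $s_i$ by a scalar family $\gamma_\nu(p)$ from Lemma~\ref{scalar}. We claim that for large $\nu$ this changes every $\Phi^\pm_{\vp,s}$ by at most $2^{-i-2}E_s^{1+b_s}$, for all $p\in\mc P$.

For all but finitely many pairs $(\vp,s)$ this holds regardless of $\nu$. Indeed, a source of generation $j$ is unaffected if $s_i$ lies above $\rho=1/j$, which leaves finitely many sources. Consider one of them, and let $s=(j,m)$ with $m$ so large that $s_i$ lies below $s$ and the layer $s$ has not yet been modified. The difference between the old and new solutions of~\eqref{constrained} has energy bounded in terms of $\vp$. It satisfies the hypotheses of Lemma~\ref{damping} at the face $\Sigma_{(j,m-1)}$. So the fluxes change by $O_\vp(K_sA_s^{-1}\exp(-N_s^2))$, which is $o(E_s^2)$ as $m\to\infty$.

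For each of the remaining pairs, the change tends to zero as $\nu\to\infty$, uniformly in $p$. To see this, let $p_\nu\to p$. The new coefficients $H$-converge to the old coefficient at $p$ in the layer $s_i$, and converge uniformly elsewhere. The solutions of~\eqref{constrained} are bounded in $H^1$ modulo constants, and they solve the homogeneous equation inside $s_i$. So along any weakly convergent subsequence the currents converge weakly as well. The limit solves~\eqref{constrained} for the old coefficient, and hence the fluxes converge. This proves the claim.

By~\eqref{contrast}, the modified coefficients converge uniformly as $i\to\infty$ to a scalar family $\gamma(p)$. Each $\gamma(p)-1$ is a uniformly convergent sum of continuous functions with disjoint compact supports in $\mc T$, and so it is continuous on $\R^n$. For the same reason $p\mapsto\gamma(p)$ is continuous in the uniform norm. Thus the fluxes of $\gamma(p)$ depend continuously on $p$. By Lemma~\ref{flux} and the claim, they satisfy
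\[\|\Phi^+_{\vp,s}+\Phi^-_{\vp,s}-p_{\vp,s}\|\leq E_s^{1+b_s},\qquad\|\Phi^+_{\vp,(j,m)}\|\leq1.\]
Hence $p\mapsto p-\Phi^+-\Phi^-$ is a continuous map from $\mc P$ to itself. By the Schauder--Tychonoff theorem it has a fixed point. Let $\gamma$ be the corresponding conductivity. Then $\Phi^+_{\vp,s}+\Phi^-_{\vp,s}=0$ for all pairs $(\vp,s)$.

Fix a source $\vp$ of generation $j$. Normalize the solution $w$ of~\eqref{constrained} to vanish above $\rho=1/j$, and put
\[\mc N(v)=\int_{\mc T}\gamma\na w\cdot\na v-\mc L(v).\]
This functional vanishes on $\mc V$, and on $\tilde g$ for all $g\in X_s$ and $s\in\mc S(\vp)$. A function that is zero near $\rho=1/j$ differs from an element of $\mc V$ by finitely many such $\tilde g$. So $\mc N(v)$ depends only on the trace of $v$ on $\rho=1/j$.

Let $g$ be a trigonometric polynomial with mean zero, and let $v$ equal $g$ near $\rho=1/j$ and zero near $\mc C$. For $s=(j,m)$ with $m$ large, $\mc N$ vanishes on the part of $v-\tilde g$ below $\Sigma_s$. Therefore
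\[\mc N(v)=\lim_{m\to\infty}\int_{\rho<\rho_s}\gamma\na w\cdot\na v=\lim_{m\to\infty}A_s\int_{\Sigma_s}\Phi^-_{\vp,s}\,g=0,\]
because $A_s\to0$ and $\|\Phi^-_{\vp,s}\|=\|\Phi^+_{\vp,s}\|\leq1$. Also $\mc N(1)=0$. Trigonometric polynomials are dense in the trace space, so $\mc N=0$. We take $w_\vp=w/(2\pi J(0))$, extended by zero.
\end{proof}

\section{Proof of the main theorem}
\begin{lemma}\label{continuity}
The functions $w_\vp$ in Theorem~\ref{hidden} are continuous.
\end{lemma}
\begin{proof}
Let $G$ be the Dirichlet Green function of $-\Div\gamma\na$ on a large ball. By~\cite{LSW}, it is continuous off the diagonal, it satisfies $G(z,z')\lesssim|z-z'|^{2-n}$, and $w_\vp=\int G(\cdot,z')\vp(z')\,d\mu(z')$. By~\eqref{kato},
\[\sup_z\int_{|z-z'|<r}|z-z'|^{2-n}\,d\mu(z')\lesssim\frac1{\log(1/r)}.\]
Cutting off $G$ near the diagonal, we see that $w_\vp$ is a uniform limit of continuous functions.
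\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
After a small change supported in $B$, we may assume that $\gamma_0$ is constant on a ball $B'$ compactly contained in $B$. Translate and dilate the construction of Theorem~\ref{hidden} so that $\overline{\mc T}\subset B'$, and multiply its conductivity by $\gamma_0$. We obtain a continuous conductivity $\gamma$ within $\epsilon/2$ of the original $\gamma_0$, and equal to it outside a compact subset of $B$. Let $\mc M$ be the linear span of the modes to which Theorem~\ref{hidden} applies. After normalizing $\mu$, we have an injective linear map $\vp\mapsto w_\vp$ from $\mc M$ to continuous $H^1$ functions supported in $\overline{\mc T}$, such that
\begin{equation}\label{source}
\int_\Omega\gamma\na w_\vp\cdot\na v=\int v\vp\,d\mu.
\end{equation}
By mollification this holds for all $v\in H^1(\Omega)\cap C(\Omega)$.

Let $u_f$ denote the solutions for $\gamma$. They are continuous in $\Omega$ by De Giorgi's theorem. Taking $v=u_f$ in~\eqref{source} gives $\int u_f\vp\,d\mu=0$ for all $\vp\in\mc M$. Thus the restrictions $u_f|_{\mc C}$ lie in a fixed finite-dimensional space of trigonometric polynomials. Consequently
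\[\mc H=\{f\in H^{1/2}(\pd\Omega):u_f=0\text{ on }\mc C\}\]
is a closed subspace of finite codimension.

Take $\vp\in\mc M$ with $\|w_\vp\|_\infty<1/2$, and put $g=1+w_\vp$ and $\gamma_\vp=g^2\gamma$. If $f\in\mc H$, then $u_f/g$ belongs to $H^1(\Omega)$ and has trace $f$. As in~\cite{OAI}, for $v\in C^\infty(\overline\Omega)$ we compute
\begin{align*}
\int_\Omega\gamma_\vp\na(u_f/g)\cdot\na v&=\int_\Omega\gamma\na u_f\cdot\na(gv)-\int_\Omega\gamma\na w_\vp\cdot\na(u_fv)\\
&=\langle\Lambda_\gamma f,v|_{\pd\Omega}\rangle-\int u_fv\vp\,d\mu\\
&=\langle\Lambda_\gamma f,v|_{\pd\Omega}\rangle.
\end{align*}
So $u_f/g$ is the solution for $\gamma_\vp$, and $\Lambda_{\gamma_\vp}f=\Lambda_\gamma f$. The symmetric form $\Lambda_{\gamma_\vp}-\Lambda_\gamma$ therefore descends to $H^{1/2}(\pd\Omega)/\mc H$. It belongs to a space of finite dimension $d$, independent of $\vp$, and it depends continuously on $\vp$ in any finite-dimensional subspace of $\mc M$.

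Choose a subspace of $\mc M$ of dimension $d+1$, and a small sphere about the origin in it. By the Borsuk--Ulam theorem, some $\vp$ on this sphere satisfies $\Lambda_{\gamma_\vp}=\Lambda_{\gamma_{-\vp}}$. The conductivities
\[\gamma_1=(1+w_\vp)^2\gamma,\qquad\gamma_2=(1-w_\vp)^2\gamma\]
are continuous by Lemma~\ref{continuity}, and they are distinct because $w_\vp\neq0$. If the sphere is small enough, they lie within $\epsilon$ of $\gamma_0$.
\end{proof}

\begin{thebibliography}{CJLT26b}
\bibitem[All02]{Al} G. Allaire, \emph{Shape optimization by the homogenization method}, Springer, New York, 2002.
\bibitem[AP06]{AP} K. Astala and L. P\"aiv\"arinta, \emph{Calder\'on's inverse conductivity problem in the plane}, Ann. of Math. \textbf{163} (2006), 265--299.
\bibitem[Bro96]{Br} R. M. Brown, \emph{Global uniqueness in the impedance-imaging problem for less regular conductivities}, SIAM J. Math. Anal. \textbf{27} (1996), 1049--1056.
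\bibitem[BT03]{BT} R. M. Brown and R. H. Torres, \emph{Uniqueness in the inverse conductivity problem for conductivities with $3/2$ derivatives in $L^p$, $p>2n$}, J. Fourier Anal. Appl. \textbf{9} (2003), 563--574.
\bibitem[Cal80]{Cal} A. P. Calder\'on, \emph{On an inverse boundary value problem}, Seminar on Numerical Analysis and its Applications to Continuum Physics, Soc. Brasil. Mat., Rio de Janeiro, 1980, 65--73.
\bibitem[CR16]{CR} P. Caro and K. M. Rogers, \emph{Global uniqueness for the Calder\'on problem with Lipschitz conductivities}, Forum Math. Pi \textbf{4} (2016), e2.
\bibitem[CJLT26a]{CJLT1} L. Chen, Y. Jiang, H. Liu and L. Tao, \emph{Determining $W^{1,n}$ conductivities for Calder\'on's problem in $\R^n$}, arXiv:2610.01529.
\bibitem[CJLT26b]{CJLT2} L. Chen, Y. Jiang, H. Liu and L. Tao, \emph{Revisiting the borderline between visibility and invisibility in the Calder\'on problem}, arXiv:2612.17170.
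\bibitem[CDS09]{CDS} S. Conti, C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{$h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings}, arXiv:0905.0370.
\bibitem[Cor00]{Co} J. Corvino, \emph{Scalar curvature deformation and a gluing construction for the Einstein constraint equations}, Comm. Math. Phys. \textbf{214} (2000), 137--189.
\bibitem[DKN19]{DKN} T. Daud\'e, N. Kamran and F. Nicoleau, \emph{On non-uniqueness for the anisotropic Calder\'on problem with partial data}, arXiv:1901.10467.
\bibitem[DT99]{DT} G. David and T. Toro, \emph{Reifenberg flat metric spaces, snowballs, and embeddings}, Math. Ann. \textbf{315} (1999), 641--710.
\bibitem[FS72]{FS} C. Fefferman and E. M. Stein, \emph{$H^p$ spaces of several variables}, Acta Math. \textbf{129} (1972), 137--193.
\bibitem[Fil01]{Fi} N. Filonov, \emph{Second-order elliptic equation of divergence form having a compactly supported solution}, J. Math. Sci. \textbf{106} (2001), 3078--3086.
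\bibitem[Hab15]{Hab} B. Haberman, \emph{Uniqueness in Calder\'on's problem for conductivities with unbounded gradient}, Comm. Math. Phys. \textbf{340} (2015), 639--659.
\bibitem[HT13]{HT} B. Haberman and D. Tataru, \emph{Uniqueness in Calder\'on's problem with Lipschitz conductivities}, Duke Math. J. \textbf{162} (2013), 497--516.
\bibitem[KB67]{KB} A. N. Kolmogorov and Ya. M. Barzdin, \emph{On the realization of networks in three-dimensional space}, Problemy Kibernet. \textbf{19} (1967), 261--268.
\bibitem[Kui55]{Ku} N. H. Kuiper, \emph{On $C^1$-isometric imbeddings I, II}, Indag. Math. \textbf{17} (1955), 545--556, 683--689.
\bibitem[LSW63]{LSW} W. Littman, G. Stampacchia and H. F. Weinberger, \emph{Regular points for elliptic equations with discontinuous coefficients}, Ann. Scuola Norm. Sup. Pisa \textbf{17} (1963), 43--77.
\bibitem[Liu26]{Liu} M. Liu, \emph{Boundary measurements and unique continuation for scalar H\"older conductivities}, arXiv:2612.10207.
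\bibitem[Man98]{Ma} N. Mandache, \emph{On a counterexample concerning unique continuation for elliptic equations in divergence form}, Math. Phys. Anal. Geom. \textbf{1} (1998), 273--292.
\bibitem[MS69]{MS} A. Marino and S. Spagnolo, \emph{Un tipo di approssimazione dell'operatore $\sum D_i(a_{ij}D_j)$ con operatori $\sum D_j(\beta D_j)$}, Ann. Scuola Norm. Sup. Pisa \textbf{23} (1969), 657--673.
\bibitem[Mil74]{Mi} K. Miller, \emph{Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients}, Arch. Rational Mech. Anal. \textbf{54} (1974), 105--117.
\bibitem[Nas54]{Na} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. \textbf{60} (1954), 383--396.
\bibitem[Ope26]{OAI} OpenAI, \emph{Nonuniqueness for bounded measurable scalar conductivities in three dimensions}, preprint, 23 September 2026, \texttt{github.com/openai/math}.
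\bibitem[Pli63]{Pl} A. Pli\'s, \emph{On non-uniqueness in Cauchy problem for an elliptic second order differential equation}, Bull. Acad. Polon. Sci. \textbf{11} (1963), 95--100.
\bibitem[SU87]{SU} J. Sylvester and G. Uhlmann, \emph{A global uniqueness theorem for an inverse boundary value problem}, Ann. of Math. \textbf{125} (1987), 153--169.
\end{thebibliography}
\end{document}
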